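\documentclass[11pt]{article}
\usepackage[a4paper,total={16.5cm,24.5cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Nm}{Nm}

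\title{Periods of Integrable Plane Maps over Finite Fields\\ and Primitive Points on Elliptic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Jogia, Roberts and Vivaldi on the periods of integrable maps over finite fields. Let $f$ be a birational map of the plane over $\Q$, of infinite order, with a first integral whose generic level curve has genus one. Then the distribution of the periods of $f$ modulo $p$, scaled by $p$ and averaged over the primes, converges to a step function with jumps at reciprocals of positive integers. The proof is unconditional. Its main step is a version of the Lang--Trotter primitive point conjecture for the fibres of an elliptic surface modulo a large prime. For a point $P$ of infinite order on a non-isotrivial elliptic curve $E$ over $\Q(t)$, we count the $t\in\F_p$ for which $P_t$ generates a subgroup of given index in $E_t(\F_p)$, with a power saving in the error term. For a general QRT map, we show that the jump at $1$ is the Lang--Trotter constant $0.4401\ldots$, and that the average over primes cannot be omitted. We also obtain the primitive point conjecture on average in every non-isotrivial family over $\Q(t)$.
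\end{abstract}

\tableofcontents

\section{Introduction}

We prove the conjecture of Jogia, Roberts and Vivaldi \cite{JRV06} that describes the periods, modulo large primes, of a birational map of the plane with an invariant pencil of curves of genus one.

In 2003, Roberts and Vivaldi \cite{RV03} proposed to detect integrability by reducing a map modulo a prime $p$. An orbit confined to a curve of genus one has at most $p+1+2\sqrt p$ points, and in their experiments the periods gathered near $p$, $p/2$, $p/3$, and so on. In \cite{JRV06}, this was traced to the fact that the map acts on each invariant curve as the translation by a point $P_t$ of an elliptic curve $E_t$, and it was related to the elliptic analogue of Artin's primitive root conjecture. The resulting prediction is that the scaled periods have a limiting distribution carried by the numbers $1/n$; see also \cite[Section 1]{RV09}. We give a formal statement in Section \ref{sec:conj}.

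The period on the curve with parameter $t$ is $\#E_t(\F_p)/i(t)$, where $i(t)$ is the index of the subgroup generated by $P_t$. So the main task is to show that $i(t)$ is rarely large. Since the equation $nP_t=O$ has $O(n^2)$ solutions $t$, the order of $P_t$ exceeds $p^{1/3-\eps}$ for almost all $t$. To our knowledge, no better exponent was known for a general family, while the conjecture requires orders comparable with $p$. The Chebotarev theorem controls the divisors of $i(t)$ only up to a small power of $p$, so a wide range of indices is reached by neither argument.

The same gap appears in the conjecture of Lang and Trotter \cite{LT77} on the primes modulo which a given rational point generates the group of an elliptic curve. Under the generalized Riemann hypothesis, Gupta and Murty \cite{GM86} treated a single point on a curve with complex multiplication, at the split primes. For other curves they had to replace the point by a group of large rank. Large rank is also assumed in \cite{AGM10}, and in the work of Hall and Voloch \cite{HV06} over function fields.

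Here we close the gap for a single section of a non-isotrivial elliptic surface. We show in Theorem \ref{th:index} that
$$
\#\{t\in\F_p: i(t)>y\}\ll_\eps p\,y^{-1+\eps}+p^{1-1/4000},
$$
and we give an asymptotic formula for the number of $t$ with a given index. Isotrivial pencils are treated by a different method in Section \ref{sec:iso}. The conjecture is proved in Theorem \ref{th:main}. In Section \ref{sec:appl} we apply the results to QRT maps and to primitive points in families.

The main idea is to create a group of large rank out of one section. If many fibres have a large index, then many elliptic curves over $\F_p$ receive isogenies of small degree from several such fibres at once. The images of the corresponding points $P_t$ generate a small group. On the other hand, these images are specializations of sections over a cover of a modular curve, and we prove with the Tate parametrization that those sections are independent. The counting argument of Gupta and Murty then shows that small groups are rare. Isogenies of small degree were used to transport points within an isogeny class, for the discrete logarithm problem, in \cite{JMV05}. Independence results of a related kind, in characteristic zero, are in \cite{BP09}.

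\subsection{Periods of integrable maps and the Jogia--Roberts--Vivaldi conjecture}\label{sec:conj}

\begin{definition}\label{def:int}
A birational map $f$ of the plane, defined over $\Q$, is called \emph{integrable} if it has infinite order and there is a rational function $I$ over $\Q$, with $I\circ f=I$, whose generic level curve is geometrically irreducible of geometric genus one.
\end{definition}

Level curves of higher genus are incompatible with infinite order. We do not consider level curves of genus zero: for $(x,y)\mapsto(x,2y)$, the question becomes Artin's problem on the order of $2$ modulo $p$.

A \emph{phase space} for $f$ is a non-empty open subset $W$ of a projective surface $S$ birational to the plane, both defined over $\Q$, such that $f$ induces a morphism $W\to S$. One may take the affine plane without the zeros of the denominators of $f$. One may also take a \emph{resolved} phase space, where $W=S$ and $f$ is an automorphism.

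These data can be reduced modulo every large prime $p$. For $z\in W(\F_p)$, the \emph{period} $T(z)$ is the least $m\ge1$ such that $z,f(z),\dots,f^{m-1}(z)$ lie in $W$ and $f^m(z)=z$. We set $T(z)=\infty$ if there is no such $m$. For $\xi>0$, let
\begin{equation}\label{eq:Dp}
\mathcal D_p(\xi)=\frac{\#\{z\in W(\F_p): T(z)\le \xi p\}}{\#\{z\in W(\F_p): T(z)<\infty\}},
\end{equation}
with the convention $0/0=0$. For a sequence $(b_p)$ defined for all large primes, we write
$$
\Av_X(b_p)=\frac1{\pi(X)}\sum_{p\le X}b_p,
$$
and call the limit as $X\to\infty$, if it exists, the \emph{mean} of $b_p$.

\begin{conjecture}[Jogia--Roberts--Vivaldi]\label{conj}
For an integrable map, the distribution functions $\Av_X(\mathcal D_p)$ converge weakly to the distribution function of a probability measure on $\{1,\frac12,\frac13,\dots\}$.
\end{conjecture}

There are other natural ways to normalize this statement. One can scale the periods by the Hasse--Weil bound, or count invariant curves instead of points. The results of Section \ref{sec:limit} cover these versions as well.

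Throughout the paper, $p$, $\ell$ and $r$ denote primes, and $\tau(n)$ is the number of divisors of $n$. Implied constants may depend on the data fixed over $\Q$ and on $\eps>0$, but never on $p$.

\section{Integrable maps and elliptic curves over $\Q(t)$}\label{sec:background}

This section expresses the periods through the index of a point on an elliptic curve, and the index through Frobenius elements.

\subsection{From an integrable map to a point on an elliptic curve}

Let $f$ be integrable. Denote by $C$ the smooth projective model over $\Q(t)$ of the curve $I=t$, and by $E$ its Jacobian. Recall that $E$ is \emph{isotrivial} if its invariant $j(t)$ is constant. Part (a) of the following statement is from \cite{JRV06}.

\begin{proposition}\label{prop:translation}
\begin{itemize}
\item[(a)] The map $f$ acts on $C$ as the translation by a point $P\in E(\Q(t))$ of infinite order.
\item[(b)] The curve $E$ is not constant over $\overline\Q(t)$. If it is isotrivial, then $j=0$ or $j=1728$.
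\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $\alpha$ be the automorphism of $E$ induced by $f$. If $\alpha\ne1$, then $1-\alpha$ is surjective, so $f$ has a geometric fixed point on $C$ and is of finite order. Hence $\alpha=1$, and $f$ is a translation.

(b) We work over $\overline\Q$. The Jacobian of a genus one fibration on a rational surface is a rational elliptic surface \cite[Section 5.6]{CD89}. In particular, $E$ is not constant, and it has a Weierstrass model whose coefficients are binary forms of degrees $4$ and $6$. If $j$ is a constant other than $0$ and $1728$, these forms are proportional to $d^2$ and $d^3$, for a quadratic form $d$ that is not a square. Then $E$ becomes constant over the double cover $u^2=d$, which has genus zero. Over this cover $P$ is a constant point, and the covering involution gives $P=-P$. This contradicts (a).
\end{proof}

\subsection{Reduction modulo $p$ and the index}

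Now let $E: y^2=x^3+a_4(t)x+a_6(t)$ be any elliptic curve with $a_4,a_6\in\Z[t]$, and let $P=(x_P,y_P)$ be a point of infinite order in $E(\Q(t))$. We fix
$$
U=\operatorname{Spec}\Z[1/M][t,1/\Delta],
$$
where $6\mid M$, and $\Delta\in\Z[t]$ has its leading coefficient and its discriminant invertible in $\Z[1/M]$. Every non-empty open subset of $\operatorname{Spec}\Z[t]$ contains such a set. We choose $U$ so that $x_P$ and $y_P$ are regular on it and $4a_4^3+27a_6^2$ is invertible. If $E$ is not isotrivial, we also make $a_4a_6$ invertible, so that $j\ne0,1728$ on $U$.

\begin{definition}
For $p\nmid M$ and $t\in U(\F_p)$, we set $N(t)=\#E_t(\F_p)$. The \emph{index} of $t$ is $i(t)=[E_t(\F_p):\langle P_t\rangle]$.
\end{definition}

When $(E,P)$ comes from an integrable map with phase space $W\subset S$, we shrink $U$ so that the following also hold:
\begin{itemize}
\item $C$ extends to an $E$-torsor $\mathcal C\to U$;
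\item the birational map $\nu:\mathcal C\to S$ is a morphism, and $f(\nu(z))=\nu(z+P)$ on $\nu^{-1}(W)$;
\item the reduced subscheme $\Sigma=\nu^{-1}(S\setminus W)$ is finite \'etale over $U$, of some degree $\kappa\ge0$.
\end{itemize}
A curve of genus one over $\F_p$ has a rational point. So $\mathcal C_t(\F_p)$ has $N(t)$ elements, and the translation by $P_t$ splits it into $i(t)$ cycles of equal length. Let $h(t)\le\kappa$ be the number of cycles that meet $\Sigma$. The proportion of cycles that avoid $\Sigma$ is
$$
\beta(t)=1-h(t)/i(t).
$$
For a resolved phase space, $\beta(t)=1$.

\begin{lemma}\label{lem:periods}
Uniformly for all sets $\mathcal T$ of positive integers,
$$
\#\{z\in W(\F_p):T(z)\in\mathcal T\}=p\sum_{t:\ N(t)/i(t)\in\mathcal T}\beta(t)+O(p^{3/2}).
$$
\end{lemma}

\begin{proof}
The morphism $\nu$ is an isomorphism over a dense open set $S^\circ\subset S$. Only $O(p)$ points of $S(\F_p)$ lie outside $S^\circ$, and only $O(p)$ points of $\mathcal C(\F_p)$ lie outside $\nu^{-1}(S^\circ)$. For $z\in\nu^{-1}(S^\circ)$, the point $\nu(z)$ is periodic in $W$ if and only if the cycle of $z$ avoids $\Sigma$, and then the two periods are equal. It remains to use the Hasse bound $N(t)=p+O(\sqrt p)$.
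\end{proof}

\subsection{Monodromy of the division points}

The compatible systems of division points of $P$ form a torsor under the Tate module $\Zh^2$ of $E$. The fundamental group $\pi_1(U_\Q)$ acts on it by affine maps $g=(A,v):z\mapsto Az+v$. We denote the images of $\pi_1(U_\Q)$ and $\pi_1(U_{\overline\Q})$ by
$$
G\subset\Zh^2\rtimes\GL_2(\Zh)
\qquad\text{and}\qquad
G^0\subset\Zh^2\rtimes\SL_2(\Zh),
$$
and their reductions modulo $n$ by $G_n$ and $G_n^0$. For $p\nmid nM$, each $t\in U(\F_p)$ has a Frobenius class $\Frob_t$ in $G_n$, with $\det A=p$.

For $g=(A,v)$, let $\iota(g)$ be the greatest common divisor, as a supernatural number, of the $2\times2$ minors of the $2\times3$ matrix $(A-1\mid v)$. It is the order of the cokernel of that matrix. The condition $n\mid\iota(g)$ depends only on the conjugacy class of $g$ modulo $n$.

\begin{lemma}\label{lem:kummer}
Let $p\nmid nM$ and $t\in U(\F_p)$. The map $nQ\mapsto\Frob_t(Q)-Q$ induces an isomorphism
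\begin{equation}\label{eq:kummer}
E_t(\F_p)/nE_t(\F_p)\simeq E_t[n]/(\Frob_t-1)E_t[n].
\end{equation}
Moreover, $n\mid i(t)$ if and only if $n\mid\iota(\Frob_t)$.
\end{lemma}

\begin{proof}
The first claim follows from the Kummer sequence and $H^1(\F_p,E_t)=0$. If $\Frob_t=(A,v)$, then \eqref{eq:kummer} sends $P_t$ to $v$. Passing to the limit over the powers of a prime $\ell\ne p$, we find that the $\ell$-part of $E_t(\F_p)/\langle P_t\rangle$ is the cokernel of $(A-1\mid v)$ over $\Z_\ell$.
\end{proof}

We use the Chebotarev theorem in the following standard form.

\begin{proposition}\label{prop:cheb}
Let $H$ be a finite quotient of $\pi_1(U[1/n])$, and let $H^0$ be the image of $\pi_1(U_{\overline\Q})$, so that $H/H^0$ is the Galois group of a number field. Let $p\nmid nM$, and let $\gamma_pH^0$ be a Frobenius element at $p$ in $H/H^0$. Then the image of $\pi_1(U_{\overline\F_p})$ is $H^0$, and for every class function $\varphi:H\to[0,1]$,
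$$
\sum_{t\in U(\F_p)}\varphi(\Frob_t)=\frac p{\#H^0}\sum_{g\in\gamma_pH^0}\varphi(g)+O(\#H^0\sqrt p).
$$
The implied constant depends only on $U$.
\end{proposition}

\begin{proof}
The complement of $U$ in $\PP^1_{\Z[1/M]}$ is \'etale over $\Z[1/M]$. By Abhyankar's lemma, the cover with group $H$ is tame along it, and the geometric monodromy group is the same in all fibres \cite[Expos\'e XIII]{SGA1}. By the Hurwitz formula, a geometric component of the cover in characteristic $p$ has genus $O(\#H^0)$ and $O(\#H^0)$ punctures. For $g\in\gamma_pH^0$, the points of this component on which Frobenius acts as $g$ are the rational points of a twist of it. By Weil's bound, there are $p+O(\#H^0\sqrt p)$ of them. Multiply by $\varphi(g)/\#H^0$ and sum over $g$.
\end{proof}

Let $\rho_p(n)$ be the proportion of elements $g\in\gamma_pG_n^0$ with $n\mid\iota(g)$. Since $\#G_n^0\le n^5$, we get
\begin{equation}\label{eq:divisible}
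\#\{t\in U(\F_p): n\mid i(t)\}=\rho_p(n)\,p+O(n^5\sqrt p),\qquad p\nmid nM.
\end{equation}

\begin{example}\label{ex:full}
Suppose that $G^0_\ell=\F_\ell^2\rtimes\SL_2(\F_\ell)$. There are $\ell^3-\ell$ matrices $A$ of determinant $p$. If $\ell\nmid p-1$, then $A-1$ has rank one for $\ell(\ell+1)$ of them, and it is never zero. If $\ell\mid p-1$, then it has rank one for $\ell^2-1$ of them, and it is zero once. In the rank one case, $v$ lies in the image of $A-1$ with probability $1/\ell$. Thus
\begin{equation}\label{eq:rho}
\rho_p(\ell)=\frac1{\ell(\ell-1)}\quad\text{if }\ell\nmid p-1,
\qquad
\rho_p(\ell)=\frac1{\ell^2}+\frac1{\ell^3-\ell}\quad\text{if }\ell\mid p-1.
\end{equation}
\end{example}

\section{Non-isotrivial case: the index modulo a large prime}\label{sec:noniso}

In this section, $E$ is any non-isotrivial elliptic curve over $\Q(t)$, $P$ is a point of infinite order, and $e$ is the degree of the rational function $j(t)$. The pair $(E,P)$ need not come from a map of the plane.

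\subsection{Small indices}

\begin{lemma}\label{lem:open}
The group $G^0$ is open in $\Zh^2\rtimes\SL_2(\Zh)$. Consequently, $P$ has infinite order in $E(\F_p(t))$ for all $p\nmid M$.
\end{lemma}

\begin{proof}
Since $j$ is not constant, the monodromy group of the periods of $E$ has finite index in $\SL_2(\Z)$. So the linear part of $G^0$ is open.

By the specialization theorem \cite[III.11.4]{Sil94}, there is $t_0\in U(\Q)$ such that $P_{t_0}$ has infinite order and $E_{t_0}$ has no complex multiplication. For such a pair, Kummer theory gives
$$
[\Q(E_{t_0}[n],n^{-1}P_{t_0}):\Q(E_{t_0}[n])]\gg n^2\quad\text{for all }n,
$$
see \cite{Rib79,LoT22}. Hence $G$ contains an open group of translations. Since $G^0$ is normal in $G$, it contains the commutators $(A-1)v$, for $v$ in that group and $A$ in the linear part of $G^0$. Taking for $A$ a non-trivial upper and a non-trivial lower unipotent integer matrix, we obtain an open group of translations in $G^0$. So $G^0$ is open.

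If $P$ had finite order modulo $p$, it would lie in $\ell E(\F_p(t))$ for all large $\ell$. By Proposition \ref{prop:cheb}, the groups $G^0_\ell$ would then have fixed points. This is impossible, since they contain all translations for large $\ell$.
\end{proof}

\begin{lemma}\label{lem:rho}
For $p\nmid nM$, we have $\rho_p(n)\ll\tau(n)^3/n^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:open}, it suffices to prove the bound $\tau(n)^3/n^2$ for the proportion among all $(A,v)$ modulo $n$ with $\det A=p$. This proportion is multiplicative, so let $n=\ell^k$.

Write $A-1=\ell^aB$, with $0\le a\le k$ maximal and $B$ defined modulo $\ell^{k-a}$. The minors involving $v$ vanish for at most $\ell^{k+a}$ vectors $v$. The conditions $\det A=p$ and $\det(A-1)=0$ determine the trace $b$ of $B$. If $2a\ge k$, this leaves at most $\ell^{3(k-a)}\ell^{k+a}\le\ell^{3k}$ pairs $(A,v)$.

If $m=k-2a>0$, then $B=\left(\begin{smallmatrix}x&y\\ z&b-x\end{smallmatrix}\right)$ is non-zero modulo $\ell$, and $x(b-x)\equiv yz\pmod{\ell^m}$. This congruence has at most $2\ell^{2m}$ solutions in which $y$ or $z$ is a unit. Otherwise, $x$ is a simple root modulo $\ell$, and there are at most $2\ell^{2m-2}$ solutions. So there are at most $3\ell^{2m}\ell^{3a}\ell^{k+a}=3\ell^{3k}$ pairs $(A,v)$.

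The total number of pairs with $\det A=p$ is at least $\frac34\ell^{5k}$. Summing over $a$, we find that the proportion is at most $4(k+1)\ell^{-2k}\le(k+1)^3\ell^{-2k}$.
\end{proof}

\subsection{Isogenies and independent sections}\label{sec:isog}

Let $p\nmid M$ be so large that $j(t)$ is not constant modulo $p$. In this subsection we work over $\F=\overline\F_p$. Over $V=\mathbb A^1\setminus\{0,1728\}$, with coordinate $s$, consider the elliptic curve with invariant $s$:
$$
\mathcal F:\ y^2=x^3+3s(1728-s)x+2s(1728-s)^2.
$$
Let $\mathbf r=(r_1,\dots,r_k)$ be distinct primes different from $p$. Let $V_{\mathbf r}\to V$ be the \'etale cover of degree $\prod(r_i+1)$ that parametrizes subgroups $C_1,\dots,C_k$ of $\mathcal F_s$ of orders $r_1,\dots,r_k$. It is an open part of the modular curve $X_0(r_1\cdots r_k)$, so it is irreducible \cite{KM85}.

\begin{definition}
We denote by $Y_{\mathbf r}$ the scheme that parametrizes a point $(s,C_1,\dots,C_k)$ of $V_{\mathbf r}$, points $t_1,\dots,t_k$ of $U$, and isomorphisms $E_{t_i}\simeq\mathcal F_s/C_i$. Let $\phi_i:E_{t_i}\to\mathcal F_s$ be the isogeny dual to the quotient map. We define sections of $\mathcal F$ over $Y_{\mathbf r}$ by
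$$
Q_i=\phi_i(P_{t_i}),\qquad i=1,\dots,k.
$$
\end{definition}

The scheme $Y_{\mathbf r}$ is an \'etale cover, of degree $2^k$, of the subscheme of $V_{\mathbf r}\times U^k$ given by $j(t_i)=j(\mathcal F_s/C_i)$. The map $j:U\to\mathbb A^1$ is flat. Hence $Y_{\mathbf r}$ is flat and quasi-finite over $V_{\mathbf r}$, of generic degree at most $(2e)^k$. In particular, each irreducible component of $Y_{\mathbf r}$ is a curve dominating $V_{\mathbf r}$.

\begin{proposition}\label{prop:indep}
There is a set of at most $e^2$ primes, depending on $p$ and called \emph{exceptional}, with the following property. If no $r_i$ is exceptional, and $L$ is the function field of any irreducible component of $Y_{\mathbf r}$, then $Q_1,\dots,Q_k$ are linearly independent over $\Z$ in $\mathcal F(L)$.
\end{proposition}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\F((q))$, with the valuation $\val(q)=1$ and the maximal ideal $\mathfrak m$. The group $1+\mathfrak m$ is uniquely divisible, and
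\begin{equation}\label{eq:power}
\val(\omega^n-1)=p^{\operatorname{ord}_p(n)}\val(\omega-1),\qquad \omega\in1+\mathfrak m,\quad n\in\Z\setminus\{0\}.
\end{equation}

We first attach an invariant to a point $Q$ on an elliptic curve $E'$ over $\Omega$ with $\val j(E')<0$. Write $E'(\Omega)=\Omega^*/q_0^\Z$ by the Tate parametrization \cite[Chapter V]{Sil94}, and let $u$ represent $Q$. The value group of $\Omega$ is $\Q$, and $\F^*$ is a torsion group. So $u^aq_0^{-b}\in1+\mathfrak m$ for some integers $a\ge1$ and $b$. Let $\langle u\rangle$ be the $a$-th root of this element in $1+\mathfrak m$. Then $u\mapsto\langle u\rangle$ is a well-defined homomorphism $E'(\Omega)\to1+\mathfrak m$, and its kernel is the torsion subgroup. The value $\langle u\rangle$ does not change when $q_0$ is replaced by a positive power. For $Q$ of infinite order, set
$$
\lambda(E',Q)=\frac{\val(\langle u\rangle-1)}{\val(q_0)}\in\Q_{>0}.
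$$
The parametrization is unique up to $u\mapsto u^{-1}$, and it is given by universal series. Thus $\lambda$ depends only on the pair $(E',Q)$, and it is preserved by field isomorphisms that rescale the valuation.

Now let $t'\in\Omega$ satisfy $\val j(t')<0$. The embedding $t\mapsto t'$ induces a place of $\F(t)$, which is a pole of $j$. It extends to an isomorphism from an algebraic closure of the completion at that place onto $\Omega$. Hence $\lambda(E_{t'},P_{t'})$, which is defined by Lemma \ref{lem:open}, depends only on the pole. So it belongs to a fixed set $\Lambda$ of at most $e$ numbers. For each $(\lambda,\lambda')\in\Lambda^2$, there is at most one ordered pair $(r,r')$ of distinct primes different from $p$ such that
$$
r\lambda/(r'\lambda')\in p^\Z.
$$
We declare the primes $r$ obtained in this way exceptional.

The Tate curve $\Omega^*/q^\Z$, with its subgroups $\mu_{r_1},\dots,\mu_{r_k}$, defines a non-constant $\Omega$-point of the irreducible curve $V_{\mathbf r}$. This gives an embedding $\F(V_{\mathbf r})\to\Omega$, which we extend to $L$. Then
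$$
\mathcal F(\Omega)=\Omega^*/q^\Z,\qquad E_{t_i}(\Omega)=\Omega^*/q^{r_i\Z},
$$
and $\phi_i$ is induced by the identity of $\Omega^*$. If $u_i$ represents $P_{t_i}$, then it also represents $Q_i$, and
$$
\val(\langle u_i\rangle-1)=r_i\lambda_i\quad\text{with }\lambda_i\in\Lambda.
$$
Let $n_1,\dots,n_k$ be integers, not all zero. By \eqref{eq:power} and the choice of the primes, the numbers $\val(\langle u_i\rangle^{n_i}-1)$ with $n_i\ne0$ are finite and pairwise distinct. Therefore $\prod\langle u_i\rangle^{n_i}\ne1$, and $\sum n_iQ_i\ne O$.
\end{proof}

The next lemma adapts the counting argument of Gupta and Murty \cite{GM86}.

\begin{lemma}\label{lem:count}
Suppose that $r_1,\dots,r_k\le R$ are not exceptional, and let $m\ge1$. The number of points of $Y_{\mathbf r}(\F)$ at which $Q_1,\dots,Q_k$ generate a group of order at most $m$ is $O_k(R^{k+1}m^{1+2/k})$.
\end{lemma}

\begin{proof}
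Let $L$ be the function field of a component, and let $d_L=[L:\F(s)]$. The sum of the numbers $d_L$ over all components is $O_k(R^k)$.

Write $\deg$ for the degree of a function in $L$. On an elliptic curve $y^2=x^3+b_4x+b_6$ over $L$, the canonical height $\hat h(Q)=\lim4^{-n}\deg x(2^nQ)$ is a non-negative quadratic form. An isogeny multiplies it by its degree, and
\begin{equation}\label{eq:height}
|\hat h(Q)-\deg x(Q)|\ll\deg b_4+\deg b_6.
\end{equation}
The constant in \eqref{eq:height} is absolute, because the duplication formula and its resultant identities have coefficients in $\Z[b_4,b_6]$; see \cite[III.4]{Sil94}.

The functions $s$ and $j(\mathcal F_s/C_i)$ have the same degree $r_i+1$ on $X_0(r_i)$. So $\deg t_i\le\deg j(t_i)=d_L$. By \eqref{eq:height}, we have $\hat h(P_{t_i})\ll d_L$, and hence $\hat h(Q_i)\ll Rd_L$.

Put $K=\lfloor m^{1/k}\rfloor$. For a non-zero integer vector $(n_i)\in[-K,K]^k$, the section $Q=\sum n_iQ_i$ is non-zero by Proposition \ref{prop:indep}, and $\deg x(Q)\ll_kK^2Rd_L$. Each point of the component where $Q$ vanishes lies under a pole of $x(Q)$. Summing over the components and the vectors, we see that some such relation holds at only $O_k(K^{k+2}R^{k+1})$ points. Finally, $(K+1)^k>m$, so the pigeonhole principle gives such a relation at every point counted in the lemma.
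\end{proof}

\subsection{Large indices}

We set $\theta=1/14$ and $\eta=1/3300$. These values are not optimized.

\begin{proposition}\label{prop:large}
We have $\#\{t\in U(\F_p):i(t)>p^\theta\}\ll p^{1-\eta+\eps}$.
\end{proposition}

\begin{proof}
We may assume that $p$ is large. Let $R=p^\eta$, and let $\mathcal R$ be the set of non-exceptional primes in $(R/2,R]$. Its cardinality is $Z\asymp R/\log R$.

\emph{Step 1: removing some traces.} For an integer $a$ with $|a|\le2\sqrt p$, let $\chi_r(a)$ be the Legendre symbol of $a^2-4p$ modulo $r$. We call $a$ \emph{regular} if:
\begin{itemize}
\item[(i)] no elliptic curve over $\F_p$ with invariant $0$ or $1728$ has trace $a$;
\item[(ii)] there is no integer $d>R$ with $d\mid p-1$ and $d^2\mid p+1-a$;
\item[(iii)] $\chi_r(a)=1$ for at least $Z/4$ primes $r\in\mathcal R$.
\end{itemize}
Condition (i) fails for at most ten values of $a$, and (ii) fails for at most $\tau(p-1)(4\sqrt p/R^2+1)$ values. As for (iii), the sum of $\chi_r$ over a period is $-1$. So for $r\ne r'$, the sum of $\chi_r\chi_{r'}$ over a period is $1$, and
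$$
\sum_{|a|\le2\sqrt p}\Big(\sum_{r\in\mathcal R}\chi_r(a)\Big)^2\ll Z\sqrt p+Z^2\Big(\frac{\sqrt p}{R^2}+R^2\Big)\ll Z\sqrt p.
$$
Only $O(1)$ primes of $\mathcal R$ divide $a^2-4p$. If (iii) fails, the inner sum is therefore at most $-Z/3$. This happens for $O(\sqrt p/Z)$ values of $a$.

By Deuring's theorem, each trace belongs to $O(p^{1/2+\eps})$ isomorphism classes of elliptic curves over $\F_p$; see \cite[Section 1]{Len87}. Each class occurs for at most $e$ values of $t$. Thus the trace of $E_t$ is regular for all but $O(p^{1-\eta+\eps})$ values of $t$. It remains to bound the set $\mathcal B$ of those $t$ with regular trace and $i(t)>p^\theta$.

\emph{Step 2: passing to isogenous curves.} If an elliptic curve over $\F_p$ has trace $a$ and $\chi_r(a)=1$, then it has exactly two subgroups of order $r$ defined over $\F_p$. For each $t\in\mathcal B$, with trace $a$, and each $r\in\mathcal R$ with $\chi_r(a)=1$, choose an isogeny $E_t\to E'$ of degree $r$ over $\F_p$. We say that $r$ \emph{marks} the pair $(E',i(t))$, where $E'$ is taken up to isomorphism over $\F_p$. Let $\sigma(E',n)$ be the number of primes that mark $(E',n)$.

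The curve $E'$ also has trace $a$. Given $E'$ and $r$, the curve $E_t$ is one of the two quotients of $E'$ of degree $r$, so there are at most $2e$ choices of $t$. By (iii),
\begin{equation}\label{eq:lower}
\sum_{(E',n)}\sigma(E',n)\ge\frac{Z\,\#\mathcal B}{8e}.
\end{equation}
In a marked pair, $n$ divides $\#E'(\F_p)$. Hence each value of $j(E')$ occurs in $O(p^\eps)$ marked pairs.

\emph{Step 3: pairs with many marks.} Let $k=56$. The pairs with $\sigma(E',n)<k$ contribute $O(p^{1+\eps})$ to \eqref{eq:lower}.

Suppose that $(E',n)$ is marked by distinct primes $r_1,\dots,r_k$, through isogenies $\phi_i:E_{t_i}\to E'$. By (i), these data give a point of $Y_{\mathbf r}(\F)$ above $s=j(E')$, at which $Q_i=\phi_i(P_{t_i})$. All the curves involved have the same number $N\le2p$ of rational points, and each $P_{t_i}$ has order $N/n$. Thus all $Q_i$ lie in $E'(\F_p)[N/n]$.

Write $E'(\F_p)\simeq\Z/d\times\Z/d'$ with $d\mid d'$. Then $d^2\mid N$, and $d\mid p-1$ by the Weil pairing. So $d\le R$ by (ii), and the points $Q_i$ generate a group of order at most
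$$
dN/n\le m:=2p^{1-\theta+\eta}.
$$
There are at most $R^k$ choices of $\mathbf r$. By Lemma \ref{lem:count}, the number of pairs with $\sigma(E',n)\ge k$ is $O(p^\eps R^{2k+1}m^{1+2/k})$. Each of them contributes at most $Z$ to \eqref{eq:lower}. Since $m^{1+2/k}\ll p^{1-1/28+\eta}$, we obtain
$$
\#\mathcal B\ll p^{1+\eps}/Z+p^{1-1/28+114\eta+\eps}.
$$
As $115\eta<1/28$, this proves the proposition.
\end{proof}

\subsection{The distribution of the index}

For $p\nmid nM$, we define
$$
\delta_p(n)=\sum_{m\ge1,\ p\nmid m}\mu(m)\rho_p(nm).
$$
The series converges absolutely by Lemma \ref{lem:rho}.

\begin{theorem}\label{th:index}
Let $E$ be a non-isotrivial elliptic curve over $\Q(t)$, let $P\in E(\Q(t))$ have infinite order, and let $c=1/4000$. For all $p\nmid M$, the following hold.
\begin{itemize}
\item[(a)] For all $y\ge1$, we have $\#\{t\in U(\F_p):i(t)>y\}\ll p\,y^{-1+\eps}+p^{1-c}$.
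\item[(b)] Uniformly for $1\le n<p$, we have $\#\{t\in U(\F_p):i(t)=n\}=\delta_p(n)\,p+O(p^{1-c})$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{eq:divisible} and Lemma \ref{lem:rho}, the number of $t$ with $y<i(t)\le p^\theta$ is
$$
\ll\sum_{y<n\le p^\theta}\Big(\frac{\tau(n)^3}{n^2}\,p+n^5\sqrt p\Big)\ll p\,y^{-1+\eps}+p^{13/14}.
$$
Together with Proposition \ref{prop:large}, this gives (a).

For (b), the indicator function of the condition $i(t)=n$ is the sum of $\mu(m)$ over all $m$ with $nm\mid i(t)$. The terms with $nm>p^\theta$ occur only when $i(t)>p^\theta$, and there are at most $\tau(i(t))\ll p^\eps$ of them for each $t$. By Proposition \ref{prop:large} and \eqref{eq:divisible}, the required number is
$$
p\sum_{m\le p^\theta/n}\mu(m)\rho_p(nm)+O(p^{13/14})+O(p^{1-\eta+\eps}).
$$
Completing the series adds $O(p^{1-\theta+\eps})$, by Lemma \ref{lem:rho}.
\end{proof}

\section{Isotrivial case: the index on average over primes}\label{sec:iso}

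In an isotrivial family, only a bounded number of groups $E_t(\F_p)$ occur for each $p$. The size of the index then depends on the factorization of a few integers, and we estimate it on average over $p$.

Let $(E,P)$ come from an integrable map, with $E$ isotrivial. By Proposition \ref{prop:translation}, we have one of two cases:
$$
y^2=x^3+g(t)x,\quad w=4;\qquad\text{or}\qquad y^2=x^3+g(t),\quad w=6.
$$
Here $g$ is not a $w$-th power in $\overline\Q(t)$. We denote by $\mathcal O$ the ring generated by the $w$-th roots of unity.

\begin{lemma}\label{lem:weber}
The rational function $x_P^{w/2}/g$ is not constant.
\end{lemma}

\begin{proof}
Suppose that it is constant, and let $u^w=g$. Then $(x_P/u^2,y_P/u^3)$ is a point with coordinates in $\overline\Q$ on the curve with $g=1$. Some automorphism over $\overline\Q(t)$ multiplies $u$ by a root of unity other than $1$. Hence this point is fixed by a non-trivial automorphism of the elliptic curve. So it has finite order, which is a contradiction.
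\end{proof}

We use the Brun--Titchmarsh inequality in $\Z$ and in $\mathcal O$. The latter \cite{HL94} states that, for an ideal $\mathfrak a$ of norm at most $\sqrt X$,
\begin{equation}\label{eq:BT}
\#\{\varpi\in\mathcal O:\ \Nm\varpi\text{ is a prime}\le X,\ \varpi\equiv1\bmod\mathfrak a\}\ll\frac{\pi(X)}{\#(\mathcal O/\mathfrak a)^*}.
\end{equation}
Our treatment of the invariant $d$ below follows the work on cyclic reductions of curves with complex multiplication; see \cite{Coj03}.

\begin{proposition}\label{prop:iso}
We have $\Av_X\big(p^{-1}\sum_{t\in U(\F_p)}\log i(t)\big)=O(1)$.
\end{proposition}

\begin{proof}
For a given $p$, the curves $E_t$ fall into at most $w$ isomorphism classes $E'$. The value of $x_P^{w/2}/g$ at $t$ depends only on the isomorphism class of the pair $(E_t,P_t)$. By Lemma \ref{lem:weber}, each pair $(E',Q)$ occurs for $O(1)$ values of $t$.

Write $E'(\F_p)\simeq\Z/d\times\Z/d'$, with $d\mid d'$ and $N=dd'$. The index of the subgroup generated by $(b,b')$ is at most $d\gcd(b',d')$. The average of $\log\gcd(b',d')$ over $b'$ is $\sum_{\ell^k\mid d'}\ell^{-k}\log\ell$. Therefore
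\begin{equation}\label{eq:log}
\frac1p\sum_t\log i(t)\ll\sum_{E'}\Big(\log d+\sum_{\ell\mid N}\frac{\log\ell}{\ell}\Big).
\end{equation}
We sum this over $p\le X$. Each $N$ has $O(1)$ prime factors above $X^{1/4}$, so we may restrict the last sum to $\ell\le X^{1/4}$.

If $p$ is inert in $\mathcal O$, then $N=p+1$ and $d\le2$. A prime $\ell\le X^{1/4}$ divides $p+1$ for $O(\pi(X)/\ell)$ primes $p\le X$. Since $\sum\ell^{-2}\log\ell$ converges, the inert primes contribute $O(\pi(X))$.

If $p$ splits, the Frobenius endomorphism of $E'$ is an element $\varpi\in\mathcal O$ of norm $p$, with
$$
N=\Nm(\varpi-1),\qquad \varpi\equiv1\bmod d.
$$
If $\ell\mid N$, then $\varpi\equiv1$ modulo a prime ideal above $\ell$. By \eqref{eq:BT}, this holds for $O(\pi(X)/\ell)$ elements $\varpi$. So the last sum in \eqref{eq:log} again contributes $O(\pi(X))$.

Finally, write $\log d=\sum_{\ell^k\mid d}\log\ell$. The number of $\varpi\equiv1\bmod\ell^k$ is $O(\pi(X)\ell^{-2k})$ for $\ell^k\le X^{1/4}$, by \eqref{eq:BT}. For larger $\ell^k$ it is $O(X\ell^{-2k})$, since $\varpi-1$ is a non-zero multiple of $\ell^k$ of absolute value at most $2\sqrt X$. Thus the terms $\log d$ contribute $O(\pi(X)+X^{3/4})$.
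\end{proof}

\section{The limiting distribution of periods}\label{sec:limit}

Suppose that $(E,P)$ comes from an integrable map, or that $E$ is non-isotrivial. Theorem \ref{th:index}(a) and Proposition \ref{prop:iso} give, in both cases,
\begin{equation}\label{eq:tight}
\lim_{y\to\infty}\ \limsup_{X\to\infty}\ \Av_X\Big(\frac1p\#\{t\in U(\F_p):i(t)>y\}\Big)=0.
\end{equation}

\subsection{Counting invariant curves}

Let $\delta(n)$ be the measure of the set $\{g\in G:\iota(g)=n\}$ for the Haar probability measure on $G$.

\begin{proposition}\label{prop:mean}
The sequence $p^{-1}\#\{t\in U(\F_p):i(t)=n\}$ has mean $\delta(n)$. Moreover, $\sum_n\delta(n)=1$, and $\delta(n)>0$ for infinitely many $n$.
\end{proposition}

\begin{proof}
Let $y\ge n$ be an integer and $m=y!$. The conditions $i(t)=n$ and $\gcd(i(t),m)=n$ are equivalent when $i(t)\le y$. By Lemma \ref{lem:kummer}, Proposition \ref{prop:cheb}, and the Chebotarev theorem for the number field with group $G_m/G_m^0$, the proportion of $t$ satisfying the second condition has a mean. That mean is the measure of $\{g:\gcd(\iota(g),m)=n\}$. As $y\to\infty$, these sets decrease to $\{g:\iota(g)=n\}$. The first two claims now follow from \eqref{eq:tight}.

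In particular, $\iota$ is finite almost everywhere. For every $n$, the condition $n\mid\iota(g)$ holds in a neighbourhood of the identity. So $\delta$ is positive at some multiple of $n$.
\end{proof}

\subsection{Counting periodic points}

From now on, $(E,P)$ comes from an integrable map with phase space $W$. If $W$ is not resolved, a positive proportion of the orbits may leave it, and the denominator in \eqref{eq:Dp} needs attention. We set
$$
b_p=\frac1p\sum_{t\in U(\F_p)}\beta(t),\qquad b_p(n)=\frac1p\sum_{t:\ i(t)=n}\beta(t).
$$

\begin{definition}
A sequence $(c_p)$ in $[0,1]$ is \emph{almost Frobenian} if for every $\eps>0$ there is a class function $\varphi$ on the Galois group of a finite Galois extension of $\Q$, with values in $[0,1]$, such that $\limsup_X\Av_X|c_p-\varphi(\Frob_p)|<\eps$.
\end{definition}

By the Chebotarev theorem and uniform continuity, every continuous function of finitely many almost Frobenian sequences has a mean.

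\begin{lemma}\label{lem:frob}
The sequences $b_p$ and $b_p(n)$ are almost Frobenian.
\end{lemma}

\begin{proof}
Let $m=y!$ and $J_t=\langle P_t\rangle+mE_t(\F_p)$. Let $i_m(t)$ be the index of $J_t$, and let $h_m(t)$ be the number of $J_t$-orbits in $\mathcal C_t(\F_p)$ that meet $\Sigma$. If $i(t)\le y$, then $J_t=\langle P_t\rangle$, so $i_m(t)=i(t)$ and $h_m(t)=h(t)$.

Take a finite \'etale Galois cover of $U[1/m]$ that splits $\Sigma$, $E[m]$, $[m]^{-1}P$, and the scheme of triples $(z,z',Q)\in\Sigma\times_U\Sigma\times_UE$ with $mQ=z-z'$. The Frobenius element of $t$ in this cover determines $\Sigma_t(\F_p)$. By \eqref{eq:kummer}, it also determines the group $E_t(\F_p)/mE_t(\F_p)$, together with the classes of $P_t$ and of all differences of points of $\Sigma_t(\F_p)$. So $i_m(t)$ and $h_m(t)$ are class functions of $\Frob_t$.

Replace $i$ and $h$ by $i_m$ and $h_m$ in the definitions of $b_p$ and $b_p(n)$. By Proposition \ref{prop:cheb}, the new sequences are class functions of $\Frob_p$ up to $O_m(p^{-1/2})$. They differ from the old ones by at most $p^{-1}\#\{t:i(t)>y\}$, and we conclude by \eqref{eq:tight}.
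\end{proof}

\begin{lemma}\label{lem:denominator}
The upper density of the set of primes with $b_p<\eps$ tends to zero with $\eps$.
\end{lemma}

\begin{proof}
If $i(t)$ is divisible by a prime $\ell\ge2\kappa$, then $\beta(t)\ge1/2$.

\emph{Non-isotrivial case.} By Lemma \ref{lem:open}, we can fix $\ell\ge2\kappa$ to which Example \ref{ex:full} applies. Then $\rho_p(\ell)\ge\ell^{-2}$, so $b_p\ge1/(3\ell^2)$ for all large $p$.

\emph{Isotrivial case.} Fix $t_0\in U(\Q)$. Let $C_0$ be the component through $(t_0,1)$ of the \'etale cover $g(t)=g(t_0)u^w$ of $U_\Q$. It is smooth and has a rational point, so it is geometrically irreducible. By Lemma \ref{lem:weber}, the morphism
$$
\psi:C_0\to E_{t_0},\qquad\psi(t,u)=(x_P/u^2,\,y_P/u^3),
$$
is not constant. Let $\ell>\ell_0=\max(2\kappa,\deg\psi)$. The curve $\{(z,Q):\psi(z)=\ell Q\}$ is geometrically irreducible, because $\deg\psi$ and $\ell^2$ are coprime. For large $p$, it has $p+O_\ell(\sqrt p)$ points over $\F_p$, and at most $6\ell^2$ of them lie above each $t$. Thus, for at least $p/(7\ell^2)$ values of $t$, we have $E_t\simeq E_{t_0}$ and $P_t\in\ell E_t(\F_p)$. If $\ell$ divides $\#E_{t_0}(\F_p)$, then $\ell\mid i(t)$ for these $t$, and $b_p\ge1/(14\ell^2)$.

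It remains to consider the primes $p$ for which $\#E_{t_0}(\F_p)$ has no prime factor in $(\ell_0,y]$, and to show that their upper density tends to zero as $y\to\infty$. For inert $p$, this number of points is $p+1$, and Dirichlet's theorem gives the bound $\prod_{\ell_0<\ell\le y}(1-\frac1{\ell-1})$. For split $p$, it is $\Nm(\varpi-1)$. The prime elements of $\mathcal O$ are equidistributed among the invertible residue classes modulo any non-zero ideal. So we get a constant multiple of $\prod_{\mathfrak l}(1-\frac1{\Nm\mathfrak l-1})$, where $\mathfrak l$ runs over the prime ideals above the primes in $(\ell_0,y]$. Both products tend to zero.
\end{proof}

Now we can prove Conjecture \ref{conj}.

\begin{theorem}\label{th:main}
Let $f$ be an integrable map and let $W$ be any phase space for it. There are numbers $\delta_W(n)\ge0$, with $\sum_{n\ge1}\delta_W(n)=1$, such that the following hold.
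\begin{itemize}
\item[(a)] For every $\xi>0$ that is not the reciprocal of an integer,
$$
\lim_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}\mathcal D_p(\xi)=\sum_{n\ge1/\xi}\delta_W(n).
$$
If $\xi p$ is replaced by $\xi(p+1+2\sqrt p)$ in \eqref{eq:Dp}, this holds for all $\xi>0$.
\item[(b)] Infinitely many of the jumps $\delta_W(n)$ are positive.
\item[(c)] If $W$ is resolved, then $\delta_W(n)=\delta(n)$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:frob}, the sequence $b_p(n)/\max(b_p,\eps)$ has a mean for every $\eps>0$. By Lemma \ref{lem:denominator}, the sequence $b_p(n)/b_p$, which lies in $[0,1]$, then has a mean as well. We denote it by $\delta_W(n)$. When $b_p\ge\eps$,
$$
0\le1-\sum_{n\le y}\frac{b_p(n)}{b_p}\le\frac{\#\{t:i(t)>y\}}{\eps p}.
$$
So \eqref{eq:tight} and Lemma \ref{lem:denominator} give $\sum_n\delta_W(n)=1$.

If $1/\xi$ is not an integer and $p$ is large, the Hasse bound shows that $N(t)/i(t)>\xi p$ if and only if $i(t)<1/\xi$. With $p+1+2\sqrt p$ in place of $p$, this equivalence holds for every $\xi>0$ and all large $p$. When $b_p\ge\eps$, Lemma \ref{lem:periods} therefore gives
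$$
1-\mathcal D_p(\xi)=\sum_{n<1/\xi}\frac{b_p(n)}{b_p}+O_{\eps,\xi}(p^{-1/2}).
$$
Averaging over $p$ and letting $\eps\to0$, we get (a).

For $n\ge2\kappa$, we have $\delta_W(n)\ge\delta(n)/2$, because $b_p\le1$ and $\beta(t)\ge1/2$ when $i(t)=n$. If $W$ is resolved, then $\beta=1$ and $b_p\to1$. So (b) and (c) follow from Proposition \ref{prop:mean}.
\end{proof}

\begin{remark}
Suppose that the generic level curve of $I$ is reducible, with components of genus one. Then $f$ acts on the base of the Stein factorization of $I$ as an automorphism of some finite order $m$, and $f^m$ is integrable in the sense of Definition \ref{def:int}. Outside $O(p)$ points, the period of $f$ in $W$ is $m$ times the period of $f^m$ in $W\cap f^{-1}W\cap\dots\cap f^{1-m}W$. So the limiting distribution exists in this case too, with jumps at the numbers $m/n$.
\end{remark}

\section{Applications}\label{sec:appl}

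\subsection{General QRT maps}

Consider a pencil of curves of bidegree $(2,2)$ in $\PP^1\times\PP^1$, defined over $\Q$. Each of the two projections defines an involution on the generic member, and their composition is the \emph{QRT map} of the pencil \cite{QRT88,Dui10}. We call the pencil \emph{general} if it has eight distinct base points and all its singular members are irreducible with one node. The blow-up $S$ of the base points is then a resolved phase space \cite{Dui10}.

\begin{proposition}\label{prop:qrt}
The QRT map of a general pencil is integrable, and $G^0=\Zh^2\rtimes\SL_2(\Zh)$.
\end{proposition}

\begin{proof}
We work over $\C$. Let $H_1,H_2\in\operatorname{Pic}S$ be the classes of the two rulings, and let $F$ be the class of a fibre. The two involutions act on the generic fibre as $z\mapsto H_i-z$. So the map is the translation by the restriction $P$ of $D=H_2-H_1$. We have $D\cdot F=0$ and $D^2=-2$.

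Suppose that $P\in\ell E(\C(t))$. Since all fibres are irreducible, $D=\ell D'+aF$ for some class $D'$ with $D'\cdot F=0$. Then $\ell^2$ divides $2$, which is absurd. So $P$ is not divisible by any prime. In particular, it has infinite order.

The group $G^0$ is the closure of the monodromy group $\Gamma\subset\Z^2\rtimes\SL_2(\Z)$ of the elliptic logarithms of $P$. Let $\Gamma_0$ be the linear part of $\Gamma$. The function $j$ is non-constant, has only simple poles, and factors through the modular curve of $\Gamma_0$. So all cusps of $\Gamma_0$ have width one, and $\pm\Gamma_0$ contains all conjugates of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Hence $\pm\Gamma_0=\SL_2(\Z)$. Since $-1$ is a square in $\SL_2(\Z)$, we get $\Gamma_0=\SL_2(\Z)$.

It follows that $\Gamma\cap\Z^2=m\Z^2$ for some $m\ge0$. Suppose that a prime $\ell$ divides $m$. Then the action of $\Gamma$ on the affine plane $[\ell]^{-1}P$ over $\F_\ell$ factors through $\SL_2(\Z)$. A loop around a nodal fibre has a fixed point in this plane, because the smooth part $\C^*$ of the fibre is divisible and multiplication by $\ell$ is \'etale. The linear part $A_1$ of this loop is conjugate to $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$, so the fixed points form a line. There is a conjugate $A_2$ of $A_1$ such that $A_1$ and $A_2$ generate $\SL_2(\Z)$ and their fixed vectors form a basis of $\Z^2$. The two fixed lines are not parallel, and their common point is fixed by $\Gamma$. Thus $P\in\ell E(\C(t))$, which is a contradiction. Therefore $m=1$.
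\end{proof}

\begin{corollary}
For the QRT map of a general pencil, with $W=S$, the following hold.
\begin{itemize}
\item[(a)] For $1/2<\xi<1$,
$$
1-\mathcal D_p(\xi)=\prod_{\ell\mid p-1}\Big(1-\frac1{\ell^2}-\frac1{\ell^3-\ell}\Big)\prod_{\ell\nmid p-1}\Big(1-\frac1{\ell(\ell-1)}\Big)+O_\xi(p^{-1/4000}).
$$
In particular, $\mathcal D_p(\xi)$ has no limit as $p\to\infty$.
\item[(b)] The limiting distribution in Theorem \ref{th:main} is the same for all general pencils. It has a positive jump at every $1/n$, and
$$
\delta(1)=\prod_\ell\Big(1-\frac{\ell^3-\ell-1}{\ell^2(\ell-1)^2(\ell+1)}\Big)=0.4401\ldots
$$
\end{itemize}
\end{corollary}

\begin{proof}
By Proposition \ref{prop:qrt}, the function $\rho_p$ is multiplicative, so $\delta_p(1)=\prod_{\ell\ne p}(1-\rho_p(\ell))$. The formula in (a) follows from Lemma \ref{lem:periods}, Theorem \ref{th:index}(b) and \eqref{eq:rho}. The product converges uniformly in $p$, and its factor at $3$ depends on $p$ modulo $3$. By Dirichlet's theorem, it has no limit.

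The determinant on $G$ is the cyclotomic character, so $G=\prod_\ell\Z_\ell^2\rtimes\GL_2(\Z_\ell)$. Thus $\delta(n)$ is a convergent product of local densities that do not depend on the pencil. The factor at $\ell\nmid n$ is the average of $1-\rho_p(\ell)$ over the invertible classes $p$ modulo $\ell$, which is the factor displayed in (b). If $\ell^k$, with $k\ge1$, exactly divides $n$, the factor is the measure of an open set containing $A=\left(\begin{smallmatrix}1&1\\ \ell^k&1\end{smallmatrix}\right)$, $v=0$. So all factors are positive.
\end{proof}

The number $\delta(1)$ above is the density predicted in \cite{LT77} for a rational point whose division fields are as large as possible.

\subsection{Primitive points in one-parameter families}

Let $E$ be a non-isotrivial elliptic curve over $\Q(t)$, and let $P\in E(\Q(t))$ have infinite order. For $t\in\Z$, let $\pi_t(X)$ be the number of primes $p\le X$ such that $p\nmid M\Delta(t)$ and $P_t$ generates $E_t(\F_p)$.

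\begin{corollary}
If $X\to\infty$ and $K/X\to\infty$, then
$$
\frac1K\sum_{1\le t\le K}\pi_t(X)=\big(\delta(1)+o(1)\big)\pi(X).
$$
The constant $\delta(1)$ is positive if and only if $\iota(g)=1$ for some $g\in G$.
\end{corollary}

\begin{proof}
Each residue class modulo $p\le X$ contains $(1+o(1))K/p$ integers $t\in[1,K]$. So the formula follows from Proposition \ref{prop:mean}.

The group $G$ is open in $\Zh^2\rtimes\GL_2(\Zh)$, by Lemma \ref{lem:open} and the surjectivity of the determinant. Hence it is the product of its $m$-adic part, for some $m$, and of the full affine groups at the primes $\ell\nmid m$. By \eqref{eq:rho}, the latter contribute a positive convergent product to $\delta(1)$. On the $m$-adic part, the condition $\gcd(\iota(g),m)=1$ is open, so it has positive measure as soon as one element satisfies it.
\end{proof}

\begin{thebibliography}{AGM10}

\bibitem[AGM10]{AGM10} A. Akbary, D. Ghioca and V. K. Murty, \emph{Reductions of points on elliptic curves}, Math. Ann. \textbf{347} (2010), 365--394.

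\bibitem[BP09]{BP09} A. Buium and B. Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, I: global results}, Duke Math. J. \textbf{147} (2009), 181--191.

\bibitem[Coj03]{Coj03} A. C. Cojocaru, \emph{Cyclicity of CM elliptic curves modulo $p$}, Trans. Amer. Math. Soc. \textbf{355} (2003), 2651--2662.

\bibitem[CD89]{CD89} F. Cossec and I. Dolgachev, \emph{Enriques Surfaces I}, Progress in Mathematics 76, Birkh\"auser, 1989.

\bibitem[Dui10]{Dui10} J. J. Duistermaat, \emph{Discrete Integrable Systems: QRT Maps and Elliptic Surfaces}, Springer, 2010.

\bibitem[GM86]{GM86} R. Gupta and M. R. Murty, \emph{Primitive points on elliptic curves}, Compositio Math. \textbf{58} (1986), 13--44.

\bibitem[HV06]{HV06} C. Hall and J. F. Voloch, \emph{Towards Lang--Trotter for elliptic curves over function fields}, Pure Appl. Math. Q. \textbf{2} (2006), 163--178.

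\bibitem[HL94]{HL94} J. Hinz and M. Lodemann, \emph{On Siegel zeros of Hecke--Landau zeta-functions}, Monatsh. Math. \textbf{118} (1994), 231--248.

\bibitem[JMV05]{JMV05} D. Jao, S. D. Miller and R. Venkatesan, \emph{Do all elliptic curves of the same order have the same difficulty of discrete log?}, ASIACRYPT 2005, Lecture Notes in Comput. Sci. 3788, Springer, 2005, 21--40.

\bibitem[JRV06]{JRV06} D. Jogia, J. A. G. Roberts and F. Vivaldi, \emph{An algebraic geometric approach to integrable maps of the plane}, J. Phys. A \textbf{39} (2006), 1133--1149.

\bibitem[KM85]{KM85} N. M. Katz and B. Mazur, \emph{Arithmetic Moduli of Elliptic Curves}, Princeton University Press, 1985.

\bibitem[LT77]{LT77} S. Lang and H. Trotter, \emph{Primitive points on elliptic curves}, Bull. Amer. Math. Soc. \textbf{83} (1977), 289--292.

\bibitem[Len87]{Len87} H. W. Lenstra, Jr., \emph{Factoring integers with elliptic curves}, Ann. of Math. \textbf{126} (1987), 649--673.

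\bibitem[LoT22]{LoT22} D. Lombardo and S. Tronto, \emph{Effective Kummer theory for elliptic curves}, Int. Math. Res. Not. (2022), 17662--17712.

\bibitem[QRT88]{QRT88} G. R. W. Quispel, J. A. G. Roberts and C. J. Thompson, \emph{Integrable mappings and soliton equations}, Phys. Lett. A \textbf{126} (1988), 419--421.

\bibitem[Rib79]{Rib79} K. A. Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. \textbf{46} (1979), 745--761.

\bibitem[RV03]{RV03} J. A. G. Roberts and F. Vivaldi, \emph{Arithmetical method to detect integrability in maps}, Phys. Rev. Lett. \textbf{90} (2003), 034102.

\bibitem[RV09]{RV09} J. A. G. Roberts and F. Vivaldi, \emph{A combinatorial model for reversible rational maps over finite fields}, Nonlinearity \textbf{22} (2009), 1965--1982.

\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

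\bibitem[Sil94]{Sil94} J. H. Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Graduate Texts in Mathematics 151, Springer, 1994.

\end{thebibliography}

\end{document}
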